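\documentclass[twoside]{article}
\usepackage{amssymb,amsthm,a4wide}
\usepackage[centertags,leqno]{amsmath}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[lemma]{Remark}
\newcommand{\E}{\mathbf{E}}
\renewcommand{\P}{\mathbf{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\ind}{\mathbf{1}}
\newcommand{\dup}{\mathrm{d}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\noindent
{\Large\bf A SHARP PHASE TRANSITION FOR A POPULATION\\[1mm] MODEL WITH NON-LOCAL COMPETITION}

\vskip 12pt\noindent
AMS 2000 Subject classification: 60K35

\vskip 12pt\noindent
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\emph{Abstract}\\[2pt]
We study a population on $\Z^d$ in which the death rate of an individual increases with the number of its neighbours. The annihilating branching process is a special case. The model is not attractive, so it is not clear that survival and extinction are separated by a single critical value. We prove that they are if $d\geq5$ and the range is large. We also show that the critical process dies out and that the critical exponents for survival and total population size take their mean-field values. For one-sided dispersal, we obtain a single critical value in every dimension. The proofs replace monotonicity by a self-duality whose duality function changes sign.

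\section{Introduction}

A duality between two Markov processes $(X_t)_{t\geq0}$ and $(Y_t)_{t\geq0}$ is an identity $\E^A[H(X_t,B)]=\E^B[H(A,Y_t)]$ for a fixed bounded function $H$. The superscripts give the initial states. Our states are subsets of $\Z^d$, which we identify with their indicator functions, and
\begin{equation}\label{eq:H}
 H(A,B)=(-\kappa)^{|A\cap B|},\qquad \kappa\in[0,1],\quad 0^0:=1 .
\end{equation}
For $\kappa=0$, this is the indicator that $A$ and $B$ are disjoint. For $\kappa>0$, we speak of a \emph{signed duality}.

Let $D$ be a finitely supported probability distribution on $\Z^d\setminus\{0\}$ and let $\delta\geq0$. In the process $(X_t)_{t\geq0}$, a site $x$ flips
\begin{equation}\label{eq:rates}
 0\to1\ \text{ at rate }\ (D*X)(x),\qquad
 1\to0\ \text{ at rate }\ \delta+\kappa\,(D*X)(x).
\end{equation}
Thus every individual dies at rate $\delta$ and sends out offspring at rate $1$. An offspring settles if it lands on an empty site. Otherwise it is lost, and with probability $\kappa$ the resident dies as well. The case $\kappa=0$ is the contact process, and $\kappa=1$ is the annihilating branching process of Bramson, Ding and Durrett~\cite{BDD91}. For every $\kappa>0$, we have a lattice model with non-local competition in the spirit of Bolker and Pacala~\cite{BP97}.

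Alkemper and Hutzenthaler~\cite{AH07} build population models from basic mechanisms, that is, from maps $\{0,1\}^2\to\{0,1\}^2$ which act on ordered pairs of sites. In these terms, the pair $(i,j)$ undergoes the pure birth mechanism $(1,0)\mapsto(1,1)$ at rate $(1-\kappa)D(j-i)$, and the mechanism
\begin{equation}\label{eq:mech}
 (1,0)\mapsto(1,1),\qquad (1,1)\mapsto(1,0)
\end{equation}
at rate $\kappa D(j-i)$. All other states of the pair are left unchanged. By Lemma~A.2 of~\cite{AH07}, only monotone mechanisms have a dual with respect to disjointness, and \eqref{eq:mech} is not monotone. Dualities of the form \eqref{eq:H} remain available; see Sudbury and Lloyd~\cite{SL95} and Jansen and Kurt~\cite{JK13}.

The first question about such a population is when it survives. For the contact process, monotonicity gives a critical death rate at once. The transition is sharp and the critical process dies out~\cite{BG90,BG91}. For $d\geq5$ and large range, the critical behaviour is mean-field~\cite{BW98,Sak01,HS04,HH13}. Campailla and Swart~\cite{CS26} have recently proved sharpness for other additive systems. Monotonicity also underlies the analysis of interacting logistic Feller diffusions by Hutzenthaler and Wakolbinger~\cite{HW07}, who point out that their methods need competition to act within sites.

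Without monotonicity, the known results typically give survival in one part of the parameter space and extinction in another, with a gap in between; see~\cite{BrG85,BDD91,Eth04,BC24}. For the annihilating branching process, it is an open problem whether there is a single critical value (cf.~\cite{LS23}). Some annihilating systems are thinnings of attractive ones and inherit their phase diagram~\cite{SL97,AS12}. For \eqref{eq:rates}, however, the attractive system would have the negative jump rate $-\kappa$.

We close the gap in two situations. Start with one individual at the origin and write
\begin{equation}
 \tau_t(x):=\P^0[x\in X_t],\quad \chi_t:=\E^0|X_t|,\quad
 \theta_t:=\P^0[X_t\neq\emptyset],\quad \theta:=\lim_{t\to\infty}\theta_t .
\end{equation}
Let $d\geq5$ and let $D$ be uniform on a box of large radius. Theorem~\ref{th:main} gives, for every $\kappa\in[0,1]$, a number $\delta_c$ such that, up to constant factors,
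\begin{equation}
 \theta\asymp\delta_c-\delta\ \ (\delta<\delta_c),\qquad
 \theta_t\asymp\frac1{1+t}\ \ (\delta=\delta_c),\qquad
 \int_0^\infty\chi_t\,\dup t\asymp\frac1{\delta-\delta_c}\ \ (\delta>\delta_c).
\end{equation}
If instead $D$ is supported in an open half-space, then Theorem~\ref{th:oriented} shows that $\theta$ is monotone in $\delta$, with no restriction on dimension or range. To our knowledge, neither result was known for any $\kappa>0$.

Let us indicate why the signs do no harm. By duality, the probability that a site is occupied is the mean of a function $F(n)$, where $n$ is the size of the intersection of a forward and a backward process. This function is not monotone, but it equals $n$ for $n\leq1$ and has increments bounded by $1$. The first property makes $\chi_t$ almost multiplicative in $t$. The second one says that the influence of a single flip is at most $\tau_t$, in \emph{every} environment. Together with a martingale, this yields an analogue of the tree-graph inequality of Aizenman and Newman~\cite{AN84}. An induction over time scales then shows that $\chi_t$ is strictly decreasing in $\delta$ as long as it stays in a fixed interval. If it reaches the upper end of this interval, then a block construction gives survival.

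The combination of two-sided inequalities with a continuity argument has been used for other models in~\cite{BFS83,DMPS26}, and an induction on time is a standard tool for the lace expansion~\cite{HSl02}. We need neither a lace expansion nor the FKG or BK inequality.

\section{Signed duality}\label{sec:duality}

The following duality is a special case of those in~\cite{SL95}.

\begin{proposition}\label{p:dual}
Let $(Y_t)_{t\geq0}$ be the process \eqref{eq:rates} with kernel $x\mapsto D(-x)$. Then $\E^A[H(X_t,B)]=\E^B[H(A,Y_t)]$ for all $A\subset\Z^d$, all finite $B\subset \Z^d$ and all $t\geq0$.
\end{proposition}
\begin{proof}
Write $H(A,B)=\prod_{y\in B}(1-(1+\kappa)A(y))$. A flip affects at most one factor. The generator of $X$, applied to $H(\cdot,B)$, therefore gives
\begin{equation}\label{eq:gen}
 (1+\kappa)\Big(\delta\sum_{y\in A\cap B}(-\kappa)^{|A\cap B|-1}
   -H(A,B)\sum_{x\in A,\,y\in B}D(y-x)\Big).
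\end{equation}
The generator of $Y$, applied to $H(A,\cdot)$, gives the same expression. It is bounded by a multiple of $|B|$, and $|Y_t|$ is dominated by a Yule process. Hence Theorem~4.4.11 of~\cite{EK86} applies.
\end{proof}

From now on, except in Theorem~\ref{th:oriented}, we assume that $d\geq5$ and that $D$ is uniform on $\{x\colon 0<\|x\|_\infty\leq L\}$. Put $\beta:=L^{-d}$. Unless stated otherwise, $\delta\leq2$, and $Y$ is an independent copy of $X$ started from $\{0\}$. We write $\la\varphi,\psi\ra:=\sum_x\varphi(x)\psi(x)$.

Let $M_t(A,x):=\P^A[x\in X_t]$ and $F(n):=\sum_{j<n}(-\kappa)^j$. Proposition~\ref{p:dual} with $B=\{x\}$ reads
\begin{equation}\label{eq:M}
 M_t(A,x)=\E\big[F\big(|A\cap(x+Y_t)|\big)\big].
\end{equation}
Note that
\begin{equation}\label{eq:F}
 \max\{0,\,n-n(n-1)\}\leq F(n)\leq\min\{n,1\}.
\end{equation}
In particular, $M_t(A,x)\leq\theta_t$. The influence of a site $y$ is
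\begin{equation}\label{eq:grad}
 \nabla_yM_t(A,x):=M_t(A\cup\{y\},x)-M_t(A\setminus\{y\},x)
 =\E\big[(-\kappa)^{|(A\setminus\{y\})\cap(x+Y_t)|};\,y\in x+Y_t\big].
\end{equation}
Hence $|\nabla_yM_t(A,x)|\leq\tau_t(x-y)$ for every $A$.

Let $(\xi_t)_{t\geq0}$ be the process started from the product measure with density $1/(1+\kappa)$. Then $\E[H(\xi_0,B)]=\ind_{B=\emptyset}$, so that
\begin{equation}\label{eq:xi}
 \E[H(\xi_t,B)]=\P^B[X_t=\emptyset],\qquad
 \rho_t:=\P[x\in\xi_t]=\frac{\theta_t}{1+\kappa}.
\end{equation}

Our error terms involve pairs of individuals. For $v\neq0$, define
\begin{equation}
 g_t(v):=\sum_x\P^0[x,\,x+v\in X_t],\qquad I(s,t):=\sum_{v\neq0}g_s(v)g_t(v).
\end{equation}
Furthermore, let $J(s,t):=\E^0\big[\sum_{y\in X_s}\sum_x\nabla_yM_t(X_s,x)\big]$.

\begin{lemma}\label{l:basic}
For all $s,t\geq0$, we have $\tau_{s+t}\leq\tau_s*\tau_t$ and
\begin{equation}\label{eq:basic}
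 \chi_s\chi_t-I(s,t)\leq\chi_{s+t}\leq\chi_s\chi_t,\qquad
 \chi_s\chi_t-2I(s,t)\leq J(s,t)\leq\chi_s\chi_t .
\end{equation}
The function $\chi$ is jointly continuous in $(t,\delta)$, and $-\partial_\delta\chi_t=\int_0^tJ(s,t-s)\,\dup s$.
\end{lemma}
\begin{proof}
Let $n_x:=|X_s\cap(x+Y_t)|$. Then $\E^0[n_x]=\tau_s*\tau_t(x)$ and $\sum_x\E^0[n_x(n_x-1)]=I(s,t)$. By \eqref{eq:M} and the Markov property, $\tau_{s+t}(x)=\E^0[F(n_x)]$. So \eqref{eq:F} gives the claims on $\tau_{s+t}$ and $\chi_{s+t}$. By \eqref{eq:grad}, $J(s,t)=\sum_x\E^0[n_x(-\kappa)^{n_x-1};n_x\geq1]$, and $n-2n(n-1)\leq n(-\kappa)^{n-1}\leq n$ for $n\geq1$. The last assertion is Duhamel's formula for a change of the death rate. Domination by the Yule process justifies the passage to the derivative.
\end{proof}

Let $p_t$ be the transition kernel of the rate $1$ random walk with step distribution $D$. The function $m_t:=M_t(A,\cdot)$ satisfies
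\begin{equation}\label{eq:ode}
 \partial_tm_t(x)=-\delta m_t(x)+(D*m_t)(x)-(1+\kappa)\sum_yD(x-y)\,\P^A[x,y\in X_t].
\end{equation}
In particular, $\tau_t\leq e^{(1-\delta)t}p_t$.

Fix $u>0$ and a bounded function $\psi\geq0$. Assume that $\psi$ is summable or that $X_0$ is finite. We repeatedly use the martingale
\begin{equation}\label{eq:mart}
 R_r:=\la M_{u-r}(X_r,\cdot),\psi\ra=\E\big[\la X_u,\psi\ra\,\big|\,X_r\big],\qquad 0\leq r\leq u .
\end{equation}
The site $y$ flips at a rate of at most $2X_r(y)+(D*X_r)(y)$. By \eqref{eq:grad}, such a flip changes $R$ by at most $(\tau_{u-r}*\psi)(y)$. The predictable covariation of the martingales for $\psi=\ind_{\{x\}}$ and $\psi=\ind_{\{x'\}}$ thus gives
\[
 |\mathrm{Cov}^A(X_t(x),X_t(x'))|\leq\int_0^t\sum_y(2m_{t-r}+D*m_{t-r})(y)\,\tau_r(x-y)\tau_r(x'-y)\,\dup r .
\]
First use $m_s\leq\theta_s$. Then take $A=\{0\}$ instead and sum over $x$. We obtain
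\begin{align}
 |\mathrm{Cov}^A(X_t(x),X_t(x+v))|&\leq3\int_0^t\theta_{t-r}\,\tau_r^{*2}(v)\,\dup r,\label{eq:cov}\\
 g_t(v)&\leq\tau_t^{*2}(v)+3\int_0^t\chi_{t-r}\,\tau_r^{*2}(v)\,\dup r .\label{eq:tree}
\end{align}
With $a_t:=\max_{x\neq0}\tau_t(x)$, we also have
\begin{equation}\label{eq:off}
 \tau_r^{*2}(v)\leq2\chi_ra_r,\qquad v\neq0 .
\end{equation}

\section{Almost multiplicativity}\label{sec:mult}

Let $c_0=c_0(d)\in(0,1]$ be the constant of Lemma~\ref{l:clt} in the appendix, and fix $K:=4/c_0$. We call a time $T<\infty$ \emph{admissible} if
\begin{equation}
 1/K\leq\chi_t\leq K\qquad\text{for all }t\leq T .
\end{equation}
The letter $C$ and the constants in $\lesssim$, $\asymp$ and $O(\cdot)$ depend only on $d$. We always assume that $L$ exceeds a number which depends only on $d$.

\begin{lemma}\label{l:mom}
Suppose that $\chi_r\lesssim1$ and $a_r\lesssim\beta(1+r)^{-9/4}$ for $r\leq t$. Then, for $r,s\leq t$,
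\begin{gather}
 \sum_{v\neq0}g_s(v)\tau_r^{*2}(v)\lesssim\beta(1+r)^{-5/4},\qquad I(r,s)\lesssim\beta,\label{eq:tri}\\
 \E^0|X_t|^2\lesssim1+t,\qquad \E^0|X_t|^3\lesssim(1+t)^2.\label{eq:mom}
\end{gather}
\end{lemma}
\begin{proof}
By \eqref{eq:off}, $\sum_{v\neq0}\tau_r^{*2}(v)\tau_{r'}^{*2}(v)\lesssim\beta(1+\max\{r,r'\})^{-9/4}$. Inserting \eqref{eq:tree} once and then a second time gives \eqref{eq:tri}. Summing \eqref{eq:tree} over $v$ gives the second moment. For the third moment, take $\psi\equiv1$ and $u=t$ in \eqref{eq:mart}. Then $0\leq R_r\lesssim|X_r|$, the jumps are $O(1)$, and the total jump rate is at most $3|X_r|$. Hence $\partial_r\E^0[R_r^3]\lesssim\E^0[|X_r|(R_r+1)]\lesssim1+t$.
\end{proof}

Let $\mu_t:=\tau_t/\chi_t$ and $\sigma_t^2:=\sum_xx_1^2\mu_t(x)$. The next proposition shows that the population spreads out during every admissible time.

\begin{proposition}\label{p:spread}
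Let $T$ be admissible. Then $a_t\lesssim\beta(1+t)^{-9/4}$ and $\chi_t\leq K^2$ for $t\leq2T$. For $10\leq t\leq T$,
\begin{equation}\label{eq:spread}
 \sum_xx_1^4\mu_t(x)\leq4\sigma_t^4,\qquad \sigma_t^d\gtrsim L^dt^{9/4},\qquad
 \mu_t(x)\lesssim\sigma_t^{-d}+e^{-t}\ind_{x=0}.
\end{equation}
\end{proposition}
\begin{proof}
We use the notion of a regular distribution and the constants $q,\eta$ of Lemma~\ref{l:reg}. Put $t_0:=\log^2L$.

First let $t\leq\min\{T,qt_0\}$ and assume that $e^{(1-\delta)t}\leq2K$. From $\tau_r\leq e^{(1-\delta)r}p_r$ and \eqref{eq:heat}, we get $a_r\lesssim\beta(1+r)^{-d/2}$ for $r\leq t$. So $g_r(v)\lesssim\beta$ by \eqref{eq:tree} and \eqref{eq:off}. Summing \eqref{eq:ode} over $x$ yields
\begin{equation}\label{eq:short}
 \chi_t=e^{(1-\delta)t}-O(\beta t).
\end{equation}
As $\chi_t\leq K$, continuity in $t$ shows that the assumption $e^{(1-\delta)t}\leq2K$ holds automatically. As $\chi_t\geq1/K$, we conclude that $\mu_t\leq(1+O(\beta t))p_t$. Now Lemma~\ref{l:reg} and \eqref{eq:heat} give \eqref{eq:spread} in this range of times. They also show, with some $c_1=c_1(d)>0$, that
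\begin{equation}\label{eq:hyp}
 \mu_t\text{ is regular}\quad\text{and}\quad\sigma_t^2\geq c_1L^2t^{9/10}
\end{equation}
for $t_0\leq t\leq\min\{T,qt_0\}$.

Suppose that \eqref{eq:hyp} holds on $[t_0,t']$, where $qt_0\leq t'<T$. On this interval,
\[
 a_r\leq K\sigma_r^{-d}\leq Kc_1^{-d/2}\beta r^{-9/4},
\]
because $d\geq5$. So Lemma~\ref{l:mom} applies on $[0,t']$, with constants which do not depend on $t'$. Let $t'<t\leq\min\{T,t'q/(q-1)\}$ and $h:=t/q$. By \eqref{eq:basic}, $\chi_{jh}\chi_h\leq(1+C\beta)\chi_{(j+1)h}$ for $j<q$. Together with $\tau_t\leq\tau_h^{*q}$, this gives
\[
 \mu_t\leq(1+C\beta)^q\mu_h^{*q}\leq(1+\eta)\mu_h^{*q}.
\]
By Lemma~\ref{l:reg}, $\mu_t$ is regular and $\sigma_t^2\geq q^{9/10}\sigma_h^2$. Hence \eqref{eq:hyp} extends to $t$ with the same $c_1$. By induction it holds on $[t_0,T]$, and this proves all claims for $t\leq T$. For $T<t\leq2T$, use $\tau_t\leq\tau_{t/2}^{*2}$ and \eqref{eq:off}.
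\end{proof}

Thus Lemma~\ref{l:mom} applies up to time $2T$ whenever $T$ is admissible. From Lemma~\ref{l:basic}, we conclude that
\begin{alignat}{2}
 \chi_{jh}\leq\chi_h^j&\leq(1+C\beta)^j\chi_{jh}&\qquad&\text{for }j\in\mathbb N,\ jh\leq T,\label{eq:mult}\\
 J(s,t-s)\asymp1,\quad-\partial_\delta\chi_t&\asymp t&&\text{for }s\leq t\leq T.\label{eq:der}
\end{alignat}
Relation \eqref{eq:der} is our substitute for monotonicity.

\begin{lemma}\label{l:theta}
If $T$ is admissible, then $\theta_t\asymp1/(1+t)$ for $t\leq T$.
\end{lemma}
\begin{proof}
The lower bound follows from $\theta_t\geq\chi_t^2/\E^0|X_t|^2$. If $\delta<1/2$, then $T\lesssim1$ by \eqref{eq:short}, and the upper bound is trivial. So let $\delta\geq1/2$ and $1\leq h\leq T$. Take $\psi\equiv1$ and $u=h$ in \eqref{eq:mart}, and keep only the spontaneous deaths in the quadratic variation. The Cauchy--Schwarz inequality and \eqref{eq:der} give
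\[
 \E|Y_h|^2\geq\delta\int_0^h\frac{J(s,h-s)^2}{\chi_s}\,\dup s\gtrsim h .
\]
By \eqref{eq:mom} and the Paley--Zygmund inequality for the size-biased law of $|Y_h|$, there is a $\gamma=\gamma(d)\in(0,1)$ with $\E[|Y_h|;|Y_h|\geq\gamma h]\geq\gamma$. By \eqref{eq:mult}, there is an integer $j=j(d)$ such that $\chi_h\leq1+\gamma/4$ for $h\leq T/j$.

Let $t\geq0$ and suppose that $h:=2/(\gamma\rho_t)\leq T/j$. Conditioning on $Y_h$ and using \eqref{eq:F}, we obtain
\[
 \rho_{t+h}=\E[F(|\xi_t\cap Y_h|)]\leq\E[\min\{\rho_t|Y_h|,1\}]
 \leq\rho_t(\chi_h-\gamma/2)\leq(1-\gamma/4)\rho_t .
\]
Iterate this from time $0$ as long as the step length is at most $T/j$. The step lengths grow at least geometrically. Hence a step which starts at time $t$ ends before time $C/\rho_t$. If the iteration stops at time $t$, then $\rho_t\lesssim1/T$. Since $\rho$ is non-increasing by \eqref{eq:xi}, we get $\rho_t\lesssim1/t$ for all $t\leq T$.
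\end{proof}

\section{The phase transition}\label{sec:transition}

We now prove the two main results. The first one relies on Proposition~\ref{p:surv} below, which states that $\theta\gtrsim1/T$ if $T$ is admissible and $\chi_T=K$.

\begin{theorem}\label{th:main}
Let $d\geq5$. There are $L_0$ and $C$, depending only on $d$, with the following property. Let $L\geq L_0$, let $D$ be uniform on $\{x\colon0<\|x\|_\infty\leq L\}$, and let $\kappa\in[0,1]$. Then there is a $\delta_c\in[1-CL^{-d},1]$ such that:
\begin{itemize}
\item[(a)] If $0\leq\delta<\delta_c$, then $C^{-1}(\delta_c-\delta)\leq\theta\leq C(\delta_c-\delta)$.
\item[(b)] If $\delta=\delta_c$, then $1\leq\chi_t\leq1+CL^{-d}$ and $C^{-1}\leq(1+t)\theta_t\leq C$ for all $t\geq0$.
\item[(c)] If $\delta>\delta_c$, then $\chi_t\leq Ce^{-(\delta-\delta_c)t/C}$ for all $t\geq0$, and $C^{-1}\leq(\delta-\delta_c)\int_0^\infty\chi_t\,\dup t\leq C$.
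\end{itemize}
\end{theorem}

\begin{remark}
The same threshold governs infinite populations. By \eqref{eq:xi}, the law of $\xi_t$ converges to a stationary distribution with density $\theta/(1+\kappa)$. This density is positive for $\delta<\delta_c$. For $\delta\geq\delta_c$, the bound $M_t(A,x)\leq\theta_t$ shows that the process converges in law to the empty state from every initial state.
\end{remark}

\begin{proof}
We write $\chi_t(\delta)$ to display the death rate. Consider the set of all $\delta\geq0$ with $\chi_t(\delta)\geq1$ for every $t$. It is closed. It contains $0$, because the last individual cannot be killed by competition. It is contained in $[0,1]$, because $\chi_t\leq e^{(1-\delta)t}$. Let $\delta_c$ be its maximum. For $\delta>\delta_c$, submultiplicativity gives $\chi_t(\delta)\to0$, and so $\theta=0$.

Assume that $\chi_t(\delta_c)>K$ for some $t$. By continuity, some $\delta\in(\delta_c,2]$ then has an admissible $T$ with $\chi_T(\delta)=K$. For this $\delta$, Proposition~\ref{p:surv} gives $\theta>0$, a contradiction. Hence every time is admissible for $\delta_c$. Letting $j\to\infty$ in \eqref{eq:mult}, we obtain $\chi_t(\delta_c)\leq1+C\beta\leq2$. Together with Lemma~\ref{l:theta}, this proves (b). Taking $t=1$ in \eqref{eq:short} shows that $1-\delta_c\lesssim\beta$.

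Now let $\delta\in[0,2]$, $\delta\neq\delta_c$, and let $\Lambda$ be the closed interval with endpoints $\delta$ and $\delta_c$. Let $T$ be the supremum of the times which are admissible for all death rates in $\Lambda$. By \eqref{eq:der}, for finite $t\in(0,T]$ the function $\chi_t(\cdot)$ is strictly decreasing on $\Lambda$, and
\begin{equation}\label{eq:gap}
 |\chi_t(\delta)-\chi_t(\delta_c)|\asymp t\,|\delta-\delta_c| .
\end{equation}
The left-hand side is at most $K$, so $T<\infty$. By compactness, $\chi_T(\cdot)$ takes the value $K$ or $1/K$ somewhere on $\Lambda$. It is monotone, and $1\leq\chi_T(\delta_c)\leq2$. Therefore $\chi_T(\delta)=K$ if $\delta<\delta_c$, and $\chi_T(\delta)=1/K$ if $\delta>\delta_c$. In both cases, \eqref{eq:gap} gives $T\asymp1/|\delta-\delta_c|$.

If $\delta<\delta_c$, then Proposition~\ref{p:surv} and Lemma~\ref{l:theta} yield $1/T\lesssim\theta\leq\theta_T\lesssim1/T$. This is (a). If $\delta>\delta_c$, then $\chi_t\leq K^{1-\lfloor t/T\rfloor}$ for all $t$ and $\chi_t\geq1/K$ for $t\leq T$. This is (c) for $\delta\leq2$. For $\delta>2$, use $e^{-(\delta+1)t}\leq\chi_t\leq e^{-(\delta-1)t}$.
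\end{proof}

For one-sided dispersal, we can apply the duality across a hyperplane in space. The signs then disappear altogether.

\begin{theorem}\label{th:oriented}
Let $d\geq1$ and $\kappa\in[0,1]$. Assume that $D$ is supported in $\{x\colon x\cdot e>0\}$ for some $e\in\Z^d$. Then $\theta$ is non-increasing in $\delta$. In particular, there is a $\delta_c\in[0,1]$ with $\theta>0$ for $\delta<\delta_c$ and $\theta=0$ for $\delta>\delta_c$.
\end{theorem}
\begin{proof}
Allow an individual at $x$ to send out offspring at rate $\lambda_{x\cdot e}$, where $(\lambda_k)$ is a bounded sequence. Fix $k\geq0$ and $t>0$. We claim that $\P^0[X_t=\emptyset]$ is non-increasing in $\lambda_k$.

Let $U:=\{x\colon x\cdot e\leq k\}$. The process $X^-:=X\cap U$ is autonomous, and its law does not depend on $\lambda_k$. Given $X^-$, the process $X^+:=X\setminus U$ starts empty and follows the dynamics on $U^c$, with additional flips $0\to1$ at rate $w_r(y)$ and $1\to0$ at rate $\kappa w_r(y)$. Here
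\[
 w_r(y):=\sum_{x\in X_r^-}\lambda_{x\cdot e}D(y-x).
\]
As in \eqref{eq:gen}, these flips add $-(1+\kappa)\la w_r,B\ra H(A,B)$ to the generator applied to $H(\cdot,B)$. Let $Y$ be the process on $U^c$ in which $y$ sends offspring to $x$ at rate $\lambda_{x\cdot e}D(y-x)$. The duality acquires a Feynman--Kac factor: for finite $B\subset U^c$,
\[
 \E\big[H(X_t^+,B)\,\big|\,X^-\big]
 =\E^B\Big[\exp\Big(-(1+\kappa)\int_0^t\la w_r,Y_{t-r}\ra\,\dup r\Big)\Big],
\]
where the expectation on the right is over $Y$ only. The law of $Y$ does not depend on $\lambda_k$, so the right-hand side is non-increasing in $\lambda_k$. Let $B$ be an independent copy of $\xi_0$, restricted to a finite set which increases to $U^c$. The average of the left-hand side converges to $\P[X_t^+=\emptyset\,|\,X^-]$. Multiplying by $\ind\{X_t^-=\emptyset\}$ and taking expectations proves the claim.

Only finitely many sites are visited up to time $t$. We may therefore raise all $\lambda_k$, one after the other, from $1$ to some $\lambda>1$, and $\theta_t$ does not decrease. By a time change, this amounts to replacing $\delta$ by $\delta/\lambda$. The case $\delta=0$ is trivial, since then $\theta=1$.
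\end{proof}

\section{Survival}\label{sec:survival}

It remains to prove the survival criterion used for Theorem~\ref{th:main}.

\begin{proposition}\label{p:surv}
If $T$ is admissible and $\chi_T=K$, then $\theta\gtrsim1/T$.
\end{proposition}

Assume the hypothesis throughout this section. Since $K\leq e^{(1-\delta)T}$, we have $\delta<1$ and $T>1$. We cannot discard individuals, as one does in block constructions for attractive systems. We therefore judge a block by its \emph{expected} population a time $s$ later. For $\ell\in\mathbb N$ and $z\in\Z$, let
\begin{equation}\label{eq:block}
 Q_z:=z\ell e_1+\{0,\dots,\ell-1\}^d,\qquad
 N_z(A):=\frac{s}{\ell^d}\sum_{x\in Q_z}M_s(A,x).
\end{equation}

\begin{lemma}\label{l:mean}
We can choose $s\geq1$, $\ell\in\mathbb N$ and $c\asymp1$ with the following properties.
\begin{itemize}
\item[(i)] We have $s\lesssim T$, $\ell^d\gtrsim L^ds^{9/4}$ and $s\theta_s\geq4c$. Moreover, $\chi_t\lesssim1$ and $\theta_t\lesssim1/(1+t)$ for $t\leq2s$.
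\item[(ii)] For all $A$ and $z$, if $N_z(A)\geq c$, then $\E^A[N_{z\pm1}(X_s)]\geq2c$.
\end{itemize}
\end{lemma}
\begin{proof}
Write $m_t:=M_t(A,\cdot)$ and let $Q'$ be one of the blocks $Q_{z\pm1}$. For (ii), we need $s\ell^{-d}\sum_{Q'}m_{2s}\geq2c$. We distinguish two cases, separated by a constant $T_0=T_0(d)$ which is chosen in the first case.

\smallskip\noindent\emph{Case 1: $T\geq T_0$.} Let $s:=T$, $h:=s/n$ and $\ell:=\lceil\sqrt n\,\sigma_h\rceil$. Here $n\geq n_0$, with $n_0$ from Lemma~\ref{l:clt}, and $h\geq10$. Until $n$, $c$ and $T_0$ are chosen, implicit constants do not depend on them.

By Lemma~\ref{l:theta}, $m_t\leq\theta_s\leq\bar\rho:=C/s$ for $t\geq s$. For $0\leq\varphi\leq\bar\rho$, define
\[
 \Phi\varphi(x):=\E\big[W-W^2;\ \bar\rho|Y_h|\leq\tfrac12\big],\qquad W:=\sum_{y\in Y_h}\varphi(x+y).
\]
On this event $W\leq1/2$, so $\Phi$ is \emph{monotone}. Let $s\leq t\leq2s$. In $m_{t+h}(x)=\E^A[F(|X_t\cap(x+Y_h)|)]$, use the bound $F(k)\geq k-k(k-1)$ on this event and $F\geq0$ off it. Then integrate over $X_t$. By \eqref{eq:cov} and \eqref{eq:tri}, the covariances contribute at most
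\[
 3\int_0^t\theta_{t-r}\sum_{v\neq0}g_h(v)\tau_r^{*2}(v)\,\dup r
 \lesssim\beta\int_0^t\frac{\dup r}{(1+t-r)(1+r)^{5/4}}\lesssim\frac\beta s .
\]
Consequently,
\begin{equation}\label{eq:step}
 m_{t+h}\geq\Phi m_t-\varepsilon,\qquad\varepsilon:=C\beta/s .
\end{equation}
Moreover, $0\leq\Phi\varphi\leq\tau_h*\varphi$, and \eqref{eq:mom} gives
\begin{equation}\label{eq:defect}
 \|\tau_h*\varphi-\Phi\varphi\|_1
 \leq\|\varphi\|_1\big(4\bar\rho^2\,\E|Y_h|^3+\|\varphi\|_\infty\E|Y_h|^2\big)
 \lesssim\|\varphi\|_1\big(n^{-2}+h\|\varphi\|_\infty\big).
\end{equation}

Let $\varphi_0\leq m_s$ be the multiple of $m_s\ind_{Q_z}$ with $\|\varphi_0\|_1=c\ell^d/s$, and put $\varphi_{j+1}:=(\Phi\varphi_j-\varepsilon)^+$ for $j<n$. By \eqref{eq:step} and induction, $\varphi_j\leq m_{s+jh}$ and $\varphi_j\leq\tau_h^{*j}*\varphi_0$. By \eqref{eq:mult}, $K\leq\chi_h^n\leq2K$ if $L$ is large, given $n$. We have $h\|\varphi_0\|_\infty\lesssim1/n$. For $j\geq1$, \eqref{eq:spread} yields
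\[
 \|\varphi_j\|_\infty\lesssim\sigma_h^{-d}\|\varphi_0\|_1+e^{-h}\|\varphi_0\|_\infty\lesssim(n^{d/2}c+e^{-h})/s .
\]
Lemma~\ref{l:clt} gives $\sum_{Q'}\tau_h^{*n}*\varphi_0\geq c_0K\|\varphi_0\|_1=4\|\varphi_0\|_1$. Subtracting the $n$ errors \eqref{eq:defect} and the $n$ errors $\varepsilon$, each of which is amplified by at most $2K$, we arrive at
\[
 \frac s{\ell^d}\sum_{Q'}m_{2s}\geq\frac s{\ell^d}\sum_{Q'}\varphi_n
 \geq c\Big(4-C\big(n^{-1}+n^{d/2}c+e^{-h}\big)\Big)-Cn\beta .
\]
Choose $n$ large, then $c$ small, then $T_0$ large, and finally $L$ large. The right-hand side is then at least $2c$. Property (i) follows from Proposition~\ref{p:spread} and Lemma~\ref{l:theta}, provided that $c$ is small enough.

\smallskip\noindent\emph{Case 2: $T<T_0$.} Then $\delta\leq1-\eta_0$, where $\eta_0:=(\log K)/T_0$; we may assume $\eta_0<1$. Put $\alpha:=1-\eta_0/2$ and $c_2:=\eta_0/8$. Choose $s=10n/\alpha$, with an integer $n\geq n_0$ so large that $c_2c_0e^{\eta_0s/2}\geq3$. Let $\sigma^2$ be the variance of a coordinate under $p_{10}$, and let $\ell:=\lceil\sqrt n\,\sigma\rceil$. Now $s\asymp1$ and $\ell\asymp L$. As $\theta_s\geq e^{-2s}$, property (i) holds for small $c$.

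By \eqref{eq:cov}, \eqref{eq:off} and \eqref{eq:heat}, the covariances of distinct sites are $O(\beta)$ up to time $2s$. So \eqref{eq:ode} shows that
\[
 \partial_tm_t\geq\alpha D*m_t-\delta m_t-C\beta\qquad\text{wherever }m_t\leq2c_2 .
\]
Let $w$ solve the corresponding linear equation on $[s,2s]$. As initial value, take the multiple $w_s\leq c_2m_s$ of $m_s\ind_{Q_z}$ with $\|w_s\|_1=c_2c\,\ell^d/s$. By \eqref{eq:heat}, $w_t\leq c_2+Cc\leq2c_2$ if $c$ is small. Wherever $w_t>m_t$, we thus have $\partial_t(w_t-m_t)\leq D*(w_t-m_t)^+$. Gronwall's inequality gives $w_t\leq m_t$. Finally, $w_{2s}=e^{(\alpha-\delta)s}p_{10}^{*n}*w_s-O(\beta)$ and $\alpha-\delta\geq\eta_0/2$. By Lemma~\ref{l:clt}, $s\ell^{-d}\sum_{Q'}m_{2s}\geq3c-O(\beta)\geq2c$.
\end{proof}

Fix $s$, $\ell$ and $c$ as in Lemma~\ref{l:mean}. For finite $S\subset\Z$, write $N_S:=\sum_{z\in S}N_z$.

\begin{lemma}\label{l:conc}
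There is a $c'=c'(d)>0$ such that, for all $A$ and $S$,
\[
 \P^A\big[N_S(X_s)\leq\E^A[N_S(X_s)]-c|S|\big]\leq\exp(-c'L^d|S|).
\]
The same bound holds with $\xi_0$ in place of $X_s$.
\end{lemma}
\begin{proof}
Consider the martingale \eqref{eq:mart} with $u\leq2s$ and summable $0\leq\psi\leq1$. Its jumps are $O(1)$. Its predictable quadratic variation grows at a rate of at most $C\la X_r,\psi_r\ra$, where
\[
 \psi_r:=\tfrac13(2\cdot\ind_{\{0\}}+D)*\mu_{u-r}*\psi,\qquad 0\leq\psi_r\leq1,\qquad\|\psi_r\|_1=\|\psi\|_1 .
\]
For $|\lambda|\leq1$, it follows that
\begin{equation}\label{eq:super}
 \exp\Big(\lambda(R_r-R_0)-C\lambda^2\int_0^r\la X_{r'},\psi_{r'}\ra\,\dup r'\Big)
\end{equation}
is a supermartingale. We use this twice.

First, let $h\leq r\leq s$. Condition on time $r-h$ and take $u=h$. As $X\leq1$ and $M_h\leq\theta_h$, we obtain
\begin{equation}\label{eq:occ}
 \log\E^A\big[e^{\lambda\la X_r,\psi\ra}\big]\leq\lambda\|\psi\|_1(\theta_h+C\lambda h),\qquad0\leq\lambda\leq1 .
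\end{equation}

Second, let $u=2s$, let $\psi$ be the indicator of $\bigcup_{z\in S}Q_z$, and put $V:=\|\psi\|_1=|S|\ell^d$. Then $R_s=N_S(X_s)\ell^d/s$. Let $\lambda:=\zeta s^{-5/4}$ with a small $\zeta>0$. Apply the Cauchy--Schwarz inequality and \eqref{eq:super} with $-2\lambda$. Then use H\"older's inequality in the time variable, and finally \eqref{eq:occ} with $h=h_r:=\min\{r,s^{3/4}\}$. This gives
\begin{align*}
 \log\E^A\big[e^{-\lambda(R_s-R_0)}\big]
 &\leq\frac1{2s}\int_0^s\log\E^A\big[e^{C\lambda^2s\la X_r,\psi_r\ra}\big]\,\dup r\\
 &\lesssim\lambda^2V\int_0^s\Big(\frac1{1+h_r}+\lambda^2sh_r\Big)\dup r
 \lesssim\lambda^2Vs^{1/4}.
\end{align*}
Hence $\P^A[R_s\leq R_0-cV/s]\leq\exp(-(c\zeta-C\zeta^2)Vs^{-9/4})$. Choose $\zeta$ small and recall that $Vs^{-9/4}\gtrsim L^d|S|$.

For the last assertion, note that a change of $\xi_0(y)$ changes $\la M_s(\xi_0,\cdot),\psi\ra$ by at most $(\tau_s*\psi)(y)$. The squares of these bounds sum to $O(V)$. The Azuma--Hoeffding inequality bounds the probability by $\exp(-V/(Cs^2))$, which suffices.
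\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:surv}]
Consider the points $(z,k)$ with $k\geq0$ and $z+k$ even. Call $(z,k)$ \emph{good} if $N_z(\xi_{ks})\geq c$. Call it \emph{closed} if it is not good although either $k=0$ or one of $(z\pm1,k-1)$ is good.

By \eqref{eq:xi} and Lemma~\ref{l:mean}(i), $\E[N_z(\xi_0)]=s\rho_s\geq2c$. Now condition on one level after the other. Lemmas~\ref{l:mean}(ii) and~\ref{l:conc} show that any $j$ given points are all closed with probability at most $p^j$, where $p:=\exp(-c'L^d)$.

This bound is all that is needed for the contour argument of oriented percolation (see Section~10 of~\cite{Dur84}). It gives the following if $p$ is smaller than an absolute constant. For every even $k$, with probability at least $1/2$, there is a path $(z_0,0),\dots,(z_k,k)$ without closed points such that $z_k=0$ and $|z_i-z_{i-1}|=1$. All points of such a path are good. Therefore
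\[
 s\theta_{(k+1)s}\geq s\rho_{(k+1)s}=\E[N_0(\xi_{ks})]\geq c/2 .
\]
Letting $k\to\infty$, we obtain $\theta\geq c/(2s)\gtrsim1/T$.
\end{proof}

\medskip\noindent
\textbf{\large Open Question:} Our proof for symmetric dispersal needs $d\geq5$ and a large range, and it does not show that $\theta$ is monotone in $\delta$. By \eqref{eq:grad} and \eqref{eq:xi}, the question is one of positivity for a signed expectation. Is $\P^A[X_t\neq\emptyset]$ increasing in $A$? By Duhamel's formula, this would give a single critical value in every dimension, including the nearest-neighbour model of~\cite{BDD91}.

\section*{Appendix}
\renewcommand{\thelemma}{A.\arabic{lemma}}
\renewcommand{\theequation}{A.\arabic{equation}}
\setcounter{lemma}{0}\setcounter{equation}{0}

We collect the random walk estimates used above. All distributions here live on $\Z^d$ and are invariant under permutations and reflections of the coordinates. For such a distribution $\mu$, let $\sigma_\mu^2:=\sum_xx_1^2\mu(x)$, and call $\sigma_\mu^{-4}\sum_xx_1^4\mu(x)$ its kurtosis. Fourier variables range over $[-\pi,\pi]^d$. Put $b:=1/d$. If the kurtosis is at most $4$, then Taylor's formula gives
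\begin{equation}\label{eq:taylor}
 0\leq\hat\mu(k)\leq1-\sigma_\mu^2|k|^2/4\qquad\text{for }|k|\leq b/\sigma_\mu .
\end{equation}

For large $L$, the kurtosis of $D$ is at most $2$ and $\sigma_D\asymp L$. The following facts are standard (cf.~\cite{HSl02}): $1-|\hat D(k)|\gtrsim1$ for $|k|\geq b/\sigma_D$, and $\max_xD^{*n}(x)\lesssim\beta n^{-d/2}$ for $n\geq1$. Hence
\begin{equation}\label{eq:heat}
 p_t(x)\leq e^{-t}\ind_{x=0}+C\beta(1+t)^{-d/2}.
\end{equation}
The kernel $p_t$ has variance $t\sigma_D^2$. For $t\geq10$, its kurtosis is at most $3+2/t\leq7/2$.

We call $\mu$ \emph{regular} if its kurtosis is at most $4$, if $\max_x\mu(x)\leq\sigma_\mu^{-d}$, and if $|\hat\mu(k)|\leq1-b^2/8$ for $|k|\geq b/\sigma_\mu$.

\begin{lemma}\label{l:reg}
There are an integer $q\geq8$ and an $\eta>0$, depending only on $d$, such that the following holds for large $L$. Let $\nu$ and $\omega$ be distributions with $\nu\leq(1+\eta)\omega$.
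\begin{itemize}
\item[(i)] If $\omega$ has kurtosis at most $7/2$, then $\nu$ has kurtosis at most $4$, and $0.9\leq\sigma_\nu^2/\sigma_\omega^2\leq1.1$.
\item[(ii)] If $\omega=\mu^{*q}$ with $\mu$ regular, then $\nu$ is regular and $\sigma_\nu^2\geq q^{9/10}\sigma_\mu^2$.
\item[(iii)] If $\omega=p_t$ with $\log^2L\leq t\leq q\log^2L$, then $\nu$ is regular.
\end{itemize}
\end{lemma}
\begin{proof}
The measure $\omega-\nu/(1+\eta)$ lies between $0$ and $\omega$ and has mass at most $\eta$. So $\|\nu-\omega\|_1\leq2\eta$. By the Cauchy--Schwarz inequality, $\sigma_\nu^2=(1+O(\sqrt\eta))\sigma_\omega^2$. This gives (i) for small $\eta$.

In (ii), the kurtosis of $\omega$ is at most $3+4/q\leq7/2$, and the bound on $\sigma_\nu^2$ follows from (i) for large $q$. Let $\mathcal B$ be the ball of radius $b/\sigma_\mu$ in case (ii) and of radius $b/\sigma_D$ in case (iii). By \eqref{eq:taylor}, $0\leq\hat\omega(k)\leq\exp(-\sigma_\omega^2|k|^2/4)$ on $\mathcal B$. We claim that
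\[
 |\hat\omega|\leq\tfrac12\ \text{ off }\mathcal B,\qquad
 (2\pi)^{-d}\int_{\mathcal B^c}|\hat\omega(k)|\,\dup k\leq\tfrac14\sigma_\omega^{-d}.
\]
In case (ii), Parseval's identity bounds the normalised integral by $(1-b^2/8)^{q-2}\sigma_\mu^{-d}$, so the claim holds for large $q$. In case (iii), $|\hat\omega|\leq e^{-t/C}$ off $\mathcal B$, so it holds for large $L$.

Fourier inversion now gives $\max_x\omega(x)\leq(\pi^{-d/2}+1/4)\sigma_\omega^{-d}\leq\sigma_\omega^{-d}/2$. For small $\eta$, it follows that $\max_x\nu(x)\leq\sigma_\nu^{-d}$, and that
\[
 |\hat\nu(k)|\leq\max\{e^{-b^2/5},\tfrac12\}+2\eta\leq1-b^2/8\qquad\text{for }|k|\geq b/\sigma_\nu .\qedhere
\]
\end{proof}

\begin{lemma}\label{l:clt}
There are $c_0\in(0,1]$ and $n_0$, depending only on $d$, with the following property. Let $\mu$ have kurtosis at most $4$ and $\sigma_\mu\geq1$. Let $n\geq n_0$ and $\ell=\lceil\sqrt n\,\sigma_\mu\rceil$. Then the blocks \eqref{eq:block} satisfy $\mu^{*n}(Q_{z\pm1}-y)\geq c_0$ for all $y\in Q_z$.
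\end{lemma}
\begin{proof}
After scaling by $\sqrt n\,\sigma_\mu$, the set $Q_{z\pm1}-y$ consists of the lattice points in a cube of side at least $1$ contained in $[-4,4]^d$. The standard Gaussian measure of such a cube is bounded below. By the multivariate Berry--Esseen theorem, the error of the Gaussian approximation is $O(n^{-1/2})$.
\end{proof}

\end{document}
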